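\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\Tr}{\operatorname{Tr}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title{The primitive solutions to $x^3+y^{3n}=z^2$ for all $n\geq 2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\geq2$ we find all coprime integers $x,y,z$ with $x^3+y^{3n}=z^2$.
The only solutions with $|y|>1$ come from $(-7)^3+2^9=13^2$. For a prime
exponent $p\geq 11$, we first show that a solution gives a point on one of two
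modular curves twisted by the $p$-torsion of a CM elliptic curve. On the first
we use a quotient of rank zero. On the second we use Heegner points to carry out
a $3$-adic Chabauty argument that is uniform in $p$.
\end{abstract}
\maketitle

\section{Introduction}

This article concerns the generalised Fermat equation $x^3+y^m=z^2$. A solution
in integers is \emph{primitive} if $\gcd(x,y,z)=1$. Darmon and Granville
\cite{DG} proved that each $m\geq7$ admits only finitely many primitive
solutions. The identity $2^3+1^m=3^2$ makes it hard to find them for all $m$ at
once.

Poonen, Schaefer and Stoll \cite{PSS} solved the case $m=7$, Bruin \cite{Br} the
case $m=9$, and Siksek and Stoll \cite{SS} the case $m=15$. Freitas,
Naskr\k{e}cki and Stoll \cite{FNS} solved $m=11$ under the generalised Riemann
hypothesis, and they give references for $m=8,10$. The work closest to ours is
that of Bennett, Chen, Dahmen and Yazdani \cite{BCDY}. They used $\QQ$-curves to
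treat $m=3p$ for primes $p\equiv1\pmod 8$ and, when $z$ is odd, also for
$p\equiv3\pmod8$ with $p\geq17$.

We extend Bruin's theorem from $m=9$ to all multiples of $3$ beyond $3$ itself.

\begin{theorem}\label{main}
Let $n\geq2$. The primitive solutions to $x^3+y^{3n}=z^2$ are given by
$$(x,y^n,z)\in\{(1,0,\pm1),(1,-1,0),(-1,1,0),(0,1,\pm1),(2,1,\pm3)\}$$
and, if $n=3$, by $(x,y,z)=(-7,2,\pm13)$.
\end{theorem}

The theorem is unconditional and needs no machine computation beyond those in
the papers we quote. We obtain nothing new for exponents $m$ prime to $3$.

The difficulty is that a Frey curve may be congruent modulo $p$ to a curve with
CM by a field in which $p$ is inert. In Section~\ref{s:zero} we exclude one such
congruence by Mazur's method \cite{Ma}, using a twist by a ring class character.
Studnia \cite{St} used such twists for CM curves with bad reduction at $p$; for us
the favourable root number comes from the prime $3$. For the congruence attached
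to $2^3+1=3^2$ we use factors of the Jacobian whose rank is half their dimension.
Chabauty's method applies to these provided a certain determinant is nonzero
modulo $3$. We prove this with a modular form on an orthogonal group.

\section{Parametrising modular curves for $x^3+y^{3p}=z^2$}

We start from the solutions to $x^3+v^3=z^2$.

\begin{theorem}[Mordell; see {\cite[Theorem 14.3.1]{Co}}]\label{mordell}
If $x^3+v^3=z^2$ with $\gcd(x,v,z)=1$, then there are coprime integers $s,t$ for
which one of the following holds.
\begin{itemize}
\item[(a)] $v=s(s^3+8t^3)$ or $v=4t(t^3-s^3)$, with $s$ odd and
$s\not\equiv t\pmod 3$.
\item[(b)] $3\nmid s$ and, for some $\epsilon=\pm1$,
$$d^2v=6s^2t^2+\epsilon(s^4-3t^4),\quad d^2(x+v)=12s^2t^2,\quad
d^3z=\pm6st(s^4+3t^4),$$
where $d=2$ if $st$ is odd and $d=1$ otherwise.
\end{itemize}
\end{theorem}

Until Section~\ref{s:end} we fix a prime $p\geq11$ and suppose that $(x,y,z)$ is
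a primitive solution to $x^3+y^{3p}=z^2$ with $|y|>1$. We put $v=y^p$.

\begin{lemma}\label{easy}
Alternative \textup{(a)} does not occur.
\end{lemma}
\begin{proof}
If $y^p=s(s^3+8t^3)$, then both factors are $p$th powers, so $(2t)^3$ is a
difference of coprime $p$th powers. By \cite{DM} we get $t=0$ and $y=1$.

Let $y^p=4t(t^3-s^3)$. Then $t^2+ts+s^2=B^p$ with $\gcd(B,6)=1$, and
$cw^2=B^p+M$, where
$$\begin{array}{lllll}
t\text{ even}:&4t=A^p,&c=1,&\pm w=s+t/2,&M=-3A^{2p}/64;\\
t\text{ odd}:&4(t-s)=A^p,&c=3,&\pm w=(s+t)/2,&M=-A^{2p}/64.
\end{array}$$
Choose the sign so that $cw\equiv1\pmod4$. The curve
$Y^2=X^3+cwX^2+\frac14cMX$ has discriminant $c^3M^2B^p$. It is semistable away
from $3$ and tamely ramified at $3$. It has a rational point of order $2$, so its
$p$-torsion is irreducible \cite{Ma,Ke}. Level lowering gives a cusp form of
weight $2$ on $\Gamma_0(18)$, and there is none.
\end{proof}

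So (b) holds. If $st$ is odd, then $(6s^2t^2-s^4+3t^4)/4\equiv2\pmod8$, so this
number is $x$ and $\epsilon=1$. In all cases $\gcd(y,6)=1$. We define $a,b$ as
follows.
$$\begin{array}{c|c|c|c|c}
&&a&b&4a^4-3b^2\\ \hline
\text{(i)}&st\text{ odd}&s&s^2-t^2&4y^p\\
\text{(ii)}&s\text{ even}&s&s^2-\epsilon t^2&\epsilon y^p\\
\text{(iii)}&t\text{ even}&t\sqrt3&s^2+3\epsilon t^2&-3\epsilon y^p
\end{array}$$
We use two Frey curves, over $\QQ$ and over $F=\QQ(\sqrt3)$:
$$E':Y^2=X^3-3xX-2z,\qquad E:Y^2=X^3+4aX^2+(2a^2+b\sqrt3)X.$$
Both have multiplicative reduction at the primes dividing $y$. The discriminant
of $E'$ is $-1728y^{3p}$. We have $3\mid z$, and either $4\mid z$ or
$x\equiv2\pmod8$. For such solutions, \cite[Lemma 2.3, Proposition 2.4, Tables 1
and 2]{FNS} give the following.

\begin{lemma}\label{fns}
The module $E'[p]$ is isomorphic to the $p$-torsion of a quadratic twist of one of
$$Y^2=X^3+3X,\qquad Y^2=X^3-3X+6,\qquad Y^2=X^3-24X+48.$$
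The third curve occurs only if $9\nmid z$ and $x\equiv-1\pmod3$.
\end{lemma}

These three curves have $j=1728,-216,-13824$ and $a_5=-4,-1,2$. For $E$ we have
\begin{gather*}
c_4=16(10a^2-3b\sqrt3),\qquad c_6=-128a(14a^2-9b\sqrt3),\\
\Delta=64(2a^2+b\sqrt3)^2(2a^2-b\sqrt3).
\end{gather*}
Let $\mu_\sigma:{}^\sigma E\to E$ be the identity for $\sigma\in G_F$, and a fixed
isogeny with kernel $\langle(0,0)\rangle$ for the other $\sigma\in G_\QQ$. This
isogeny is defined over $\QQ(\zeta_{24})$. Then $\sigma\mapsto\mu_\sigma\circ\sigma$
is a homomorphism $\rho:G_\QQ\to\mathrm{PGL}(E[p])$. We write $E_0,\rho_0$ for the
objects obtained from $(a,b)=(1,0)$, that is, from $s=t=1$. The curve $E_0$ has CM
by $\OO_K=\ZZ[\delta]$, where $\delta=\sqrt{-2}$ and $K=\QQ(\delta)$. The next two
lemmas also hold for $\rho_0$, as an instance of case (i). Throughout, $\omega$ is
a primitive cube root of unity.

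\begin{lemma}\label{inertia}
On the inertia group $I_2$, the representation $\rho$ cuts out
$\QQ_2^{\mathrm{nr}}(\zeta_8)$. In case \textup{(iii)}, $\rho(I_3)$ is cyclic of
order $4$. In the other cases $\rho(I_3)$ has order $2$, and the decomposition
group at $3$ has abelian image with an element of order greater than $2$.
\end{lemma}
\begin{proof}
The curve $E$ has potentially good reduction at $2$ and $3$. An inertia element
outside $G_F$ acts through an endomorphism of degree $2$ of the reduction, which
is not scalar modulo $p$. So it is enough to find the kernel of $\rho$ on the
inertia groups of $F$.

Over a field containing $\omega$ and $\Delta^{1/3}$, the field of definition of
the subgroups of order $3$ is generated by the square roots of
$R_k=c_4-12\omega^k\Delta^{1/3}$, and $R_0R_1R_2=c_6^2$. In
$F\QQ_2^{\mathrm{nr}}$, odd integers and units congruent to $1$ modulo $4$ are
squares. Let $k=1,2$. In case (i) we have $8\mid b$, so $R_k$ is
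$2(5-3\omega^k)=-2\omega^k(2-\omega^{2k})^2$ up to squares. In the other cases it
is $\sqrt3(1-\omega^k)$, or equivalently $\sqrt{-1}$, up to squares. Either way the
extension is generated by $\sqrt2$. The subgroup of inertia acting by $\pm1$ is
the same for $E[3]$ and $E[p]$, which proves the first claim.

In case (iii), $\Delta$ has valuation $3$ at $\sqrt3$, so inertia of $F$ acts on
$E[p]$ through a cyclic group of order $4$. Hence $\rho(I_3)$ is tame of order
$4$. In the other cases $E$ has good ordinary reduction at $\sqrt3$, with
endomorphism ring $\OO_K$ and Frobenius $\pm1\pm\delta$.
\end{proof}

\begin{lemma}\label{cm}
The representation $\rho$ comes from a newform of weight $2$ and level $2^i3^j$
that has CM by $K$ in cases \textup{(i), (ii)} and by $\QQ(\sqrt{-1})$ in case
\textup{(iii)}.
\end{lemma}
\begin{proof}
At primes not dividing $6$, the curve $E$ is semistable and the valuation of
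$\Delta$ is divisible by $p$. By Tate's lifting theorem, $\rho$ lifts to an odd
representation into $\mathrm{GL}_2(\overline\FF_p)$ that agrees with $E[p]$ on
inertia at these primes. The lift is irreducible because $\rho(I_2)$ is a
four-group. By \cite{KW} it comes from a newform of weight $2$ and level $2^i3^j$.
Let $\Pi$ be its automorphic representation.

The components $\Pi_2,\Pi_3$ are not special, since $\rho(I_2),\rho(I_3)$ are not
$p$-groups. Their projective inertia images therefore have order prime to $p$ and
are as in Lemma~\ref{inertia}. We bound the number $m$ of newforms of weight $2$,
unramified outside $6$, with the same inertial parameters as $\Pi$. All of them
contain the same type $\tau=\tau_2\otimes\tau_3$ of
$\mathrm{GL}_2(\ZZ_2\times\ZZ_3)$; see \cite{He}.

At $2$, the four-group is its own centraliser and cuts out an abelian extension
of $\QQ_2$, so it is the whole projective image. Its characters have conductor
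exponents $2,3,3$. Thus the parameter is induced from a character $\xi$ of a
quadratic field of discriminant exponent $2$, and $\xi/\xi^c$ has conductor
$\mathfrak p^4$. If $u/u^c\equiv1\pmod{\mathfrak p^5}$, then
$u\in\QQ_2^*(1+\mathfrak p^5)$. So $\xi$ is trivial on the elements of norm $1$ in
$1+\mathfrak p^5$, and some twist of $\Pi_2$ has conductor exponent at most $7$.
The minimal exponent is odd, say $2r+1$, because the parameter is irreducible on
inertia. Hence $\tau_2$ is induced from the Iwahori subgroup and has dimension
$3\cdot2^{r-1}\leq12$.

In cases (i) and (ii), $\Pi_3$ is a principal series whose characters have
quadratic ratio on $\ZZ_3^*$, and $\dim\tau_3=4$. In case (iii) it is a twist of
the depth zero supercuspidal attached to a character of $\FF_9^*$ of order $8$,
and $\dim\tau_3=2$. In both situations $\tau_3(-1)=-1$.

An element of order $4$ in $\mathrm{SL}_2(\ZZ)$ is conjugate to its negative in
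$\mathrm{GL}_2(\ZZ_3)$, so it has trace $0$ on $\tau_3$. An element of order $3$
fixes no line modulo $2$, so it has trace $0$ on $\tau_2$. Also $\tau$ has no
invariants. The Eichler--Shimura isomorphism now gives
$$2m\leq\dim H^1(\mathrm{PSL}_2(\ZZ),\tau^\vee)
=(1-\tfrac12-\tfrac13)\dim\tau\leq2\dim\tau_3 .$$
So $m\leq4$ in cases (i), (ii), and $m\leq2$ in case (iii). But the inertial
parameters are preserved by the $8$ characters modulo $24$ in cases (i), (ii), and
by the $4$ characters modulo $8$ in case (iii). Hence $\Pi$ has CM by a field of
discriminant dividing $24$, respectively $8$. By Lemma~\ref{inertia}, the prime
$3$ splits in this field in cases (i), (ii) and does not in case (iii).
\end{proof}

\begin{lemma}\label{congr}
In cases \textup{(i)} and \textup{(ii)} we have $3\mid b$, and there is an
isomorphism $\phi:E_0[p]\to E[p]$ carrying $\rho_0$ to $\rho$. In case
\textup{(iii)}, the first curve of Lemma~\ref{fns} occurs.
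\end{lemma}
\begin{proof}
Let $q\in\{5,7,11\}$ be inert in the CM field. We claim that $E$ is supersingular
at $q$. For $q=5,7$ we have $q\nmid y$, since $q$ is inert in $F$. Frobenius then
acts through an endomorphism of degree $2q$ whose trace is divisible by $p$, hence
zero. For $q=11\neq p$, the trace of Frobenius on $E[p]$ vanishes, which excludes
multiplicative and ordinary reduction. For $q=11=p$, the module $E[p]$ is locally
irreducible.

In case (iii) with $\epsilon=-1$, take $q=7$. Then $c_6\equiv0$, so
$7\mid t(s^2-3t^2)$ and $7\mid t$. With $\epsilon=1$, take $q=11$. Then
$c_4c_6\equiv0$, so $11\mid t$ or $s^2+3t^2\equiv\pm2t^2$. As $-1$ and $-5$ are
non-residues, $11\mid t$. Thus $q\mid z$ and $E'$ is supersingular at $q$. So is
the curve congruent to it, by the argument just given. The invariants $-216$ and
$-13824$ are ordinary modulo $7$ and $11$.

In cases (i) and (ii), take $q=5$. Then $c_4\equiv0$, so $5\mid b$,
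$x\equiv2v$ and $j(E')\equiv-13824\pmod5$. Hence $a_5(E')=\pm2$ and the third
curve of Lemma~\ref{fns} occurs. It follows that $3\nmid t$ and $\epsilon=1$, so
$3\mid b$.

Finally let $\lambda,\lambda_0$ be Hecke characters of $K$, of the same infinity
type, that give the newforms for $\rho,\rho_0$. By Lemma~\ref{inertia},
$\lambda/\lambda^c$ and $\lambda_0/\lambda_0^c$ restrict to the same quadratic
character on inertia at each prime above $6$. Since $K$ has class number $1$, they
are equal. So $\rho$ and $\rho_0$ are conjugate over $\overline\FF_p$. On $G_F$,
the conjugating element intertwines $E_0[p]$ with a twist of $E[p]$, and the twist
is quadratic because the determinants agree. These modules are absolutely
irreducible, so a multiple of that element is defined over $\FF_p$.
\end{proof}

\section{Rational points on the curve of level $3p$}\label{s:zero}

Let $V$ be a plane over $\FF_p$ and $G=\mathrm{PGL}(V)$. For $r=2,3$, let
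$X_r/\QQ$ be the complete modular curve of triples $(A,H,\phi)$, where $H$ is a
subgroup of order $r$ of the elliptic curve $A$, and $\phi:V\to A[p]$ is an
isomorphism up to scalars. It has two geometric components, and $G$ acts on it by
composition. We map points to $\mathrm{Jac}(X_r)\otimes\QQ$ by subtracting a cusp
on the same component. The choice is immaterial by the Manin--Drinfeld theorem.

We need the following extension of results of Kolyvagin and Bertolini--Darmon.

\begin{theorem}[Nekov\'a\v r]\label{nek}
Let $\Pi$ be a cuspidal representation of weight $2$ with trivial central
character and without CM, and let $A_\Pi$ be its abelian variety. Let $\chi$ be a
ring class character of an imaginary quadratic field $k$. Let $W$ be the subspace
of $A_\Pi(\overline\QQ)\otimes\overline\QQ$ on which the Hecke operators act as on
$\Pi$ and $G_k$ acts by $\chi$.
\begin{itemize}
\item[(a)] If $L(\Pi_k\otimes\chi,\frac12)\neq0$, then $W=0$ \cite{N2}.
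\item[(b)] If a point with CM by $k$ on a modular curve has an image in $A_\Pi$
with nonzero projection to $W$, then $\dim W=1$ \cite{N1}.
\end{itemize}
\end{theorem}

\begin{lemma}\label{three}
Case \textup{(iii)} does not occur.
\end{lemma}
\begin{proof}
If $p\equiv1\pmod4$, then Galois acts on $E'[p]$ through the normaliser of a split
Cartan subgroup. By \cite{BPR,BDMTV} the curve $E'$ has CM, contrary to $|y|>1$.

So let $p\equiv3\pmod4$ and $k=\QQ(i)$. Take for $V$ the $p$-torsion of
$Y^2=X^3+3X$, with projective Galois action $n$. Let $C\subset G$ be the image of
$(\ZZ[i]/p)^*$, and let $\phi:V\to E'[p]$ be given by Lemma~\ref{congr}. Choose a
prime $l\mid y$. As $V$ is irreducible at $p$, we have $l\neq p$. The eigenvalues
of Frobenius at $l$ have ratio $l$, so $l\equiv\pm1\pmod p$. In particular
$l\nmid\#G$.

For $E'$ we have $R_0=144(x+v)=3(24st)^2$. So the four subgroups of order $3$ of
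$E'$ fall into two pairs, conjugate over $F$. Give the pairs opposite signs and
put $D=\sum_H\pm(E',H,\phi)$. Then $\sigma D=\chi_F(\sigma)\,D\,n(\sigma)$, where
$\chi_F$ is the quadratic character of $F$.

Let $\psi$ be a character of $C$ with $\psi(i)=-1$. The group $G_k$ acts on the
$\psi$-component of $D$ by $\chi=\chi_F\cdot(\psi\circ n)$. Our CM curve is the
quartic twist by $3$ of $Y^2=X^3+X$, so $\chi=\psi\circ n_1$, where $n_1$ belongs
to the latter curve. Its Frobenius elements lie in $\ZZ[2i]$. Thus $\chi$ is the
idele class character given by $u\mapsto\psi(u_p)^{\pm1}$ on the unit ideles of
$\ZZ[2i]$, an order of class number $1$.

The definite quaternion algebra of discriminant $3$ has maximal order
$\ZZ[\omega]+\ZZ[\omega]j$, with $j^2=-1$, of class number $1$. Embed $\ZZ[2i]$ by
$2i\mapsto\sqrt{-3}+j$, and identify the order modulo $p$ with $\mathrm{End}(V)$
compatibly. Its units give a subgroup $S\subset G$ of order $6$. Functions on
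$S\backslash G$ are automorphic forms, and their toric periods against
$\chi^{\pm1}$ are the sums over $C$ against $\psi$.

Write $e_S,e_\psi$ for the idempotents in the group algebra of $G$. Suppose that
$e_\psi e_S\neq0$ on an irreducible representation $\tau$. Then $\dim\tau>1$, as
$\psi(i)=-1$, and some eigenform of type $\tau$ has a nonzero period. By
Jacquet--Langlands and Waldspurger's theorem \cite{Wa}, there is a cuspidal $\Pi$
on $X_3$, new at $3$ and containing $\tau$, with
$L(\Pi_k\otimes\chi^{\pm1},\frac12)\neq0$. It has no CM, being special at $3$. By
Theorem~\ref{nek}(a), the $l$-adic integral $\int_Df$ vanishes for every
differential $f\in e_\psi\tau\subset\Pi$.

Over $\overline\QQ_l$, the curve $E'$ is a Tate curve whose parameter $q$ has
valuation $3p\,v_l(y)$. Three points of $D$ reduce to one cusp of width $3p$, with
local parameters $\omega^jq^{1/3p}$. The fourth has parameter $q^{1/p}$ at another
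cusp. For $l$-integral $f$ we get
$$\int_Df=\pm2\omega^ja_1(f)\,q^{1/3p}+\text{terms of valuation greater than }
v_l(y),$$
where $a_1(f)$ is the first coefficient at the first cusp. This functional
transforms by a nontrivial character $\kappa$ of a subgroup $U\subset G$ of order
$p$. It is nonzero modulo $l$ on the integral forms in $\tau$. Otherwise the Hecke
relations would kill all coefficients of index prime to $p$, and $U$ would act
trivially on $\tau$ modulo $l$.

The $\kappa$-eigenspace of $\tau$ is a line. So we reach a contradiction once we
find $\tau,\psi$ with $e_\kappa e_\psi e_S\neq0$ on $\tau$ modulo $l$. The sum of
our idempotents $e_\psi$ is $(1-[i])/2$. It therefore suffices that
$e_\kappa(1-[i])e_S\neq0$ in $\overline\FF_l[G]$, which holds if $[i]\notin US$.
The products of $(\sqrt{-3}+j)/2$ with units have norm $1$ and trace
$0,\pm\frac12,\pm1$ or $\pm\frac32$. None of these is $\pm2$ modulo $p$.
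\end{proof}

\section{Theta forms on $X_2\times X_2$}\label{s:theta}

This section is independent of the solution, and we reuse the letters $x,y$. We
assume that $p\geq11$ is inert in $K$. Take $V=E_0[p]$ and let $C\subset G$ be the
image of $(\OO_K/p)^*$, a cyclic group of order $p+1$. Put
$Q=(E_0,\ker\delta,\mathrm{id})\in X_2$ and $\pi=1+\delta$. We embed
$\overline\QQ$ in $\overline\QQ_3$ so that $\pi$ is not a unit. Congruences are
modulo the maximal ideal unless a modulus is given.

Let $\HH$ be the Hurwitz order, with norm $N$. Let $R$ be the lattice of integral
$2\times2$ matrices with even lower right entry. Give $\Lambda=R\oplus\HH$ the
quadratic form $\mathsf q(A,\eta)=\det A+N\eta$, of signature $(6,2)$. Let
$M\subset\Lambda$ consist of the vectors $(m,m',\eta)=(\mat0{m'}m0,\eta)$. The cone
over the symmetric domain of $\Lambda$ consists of the multiples of the isotropic
vectors
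$$Z=\left(\mat{z_1z_2-N\xi}{z_1}{z_2}1,\ \xi\right),$$
where $\xi\in\HH\otimes\CC$, $\operatorname{Im}z_1>0$ and
$\operatorname{Im}z_1\operatorname{Im}z_2>N(\operatorname{Im}\xi)$. With
$\mathbf e(z)=\exp(2\pi iz)$, put
\begin{equation}\label{fourier}
\vartheta(Z)=1+24\sum_\lambda\sigma^*(\lambda)\,
\mathbf e(mz_1+m'z_2+\Tr\eta\bar\xi).
\end{equation}
Here $\lambda=(m,m',\eta)$ runs over the nonzero isotropic vectors of $M$ with
$m,m'\geq0$, and $\sigma^*(\lambda)$ is the sum of the odd positive integers
dividing $\lambda$. We extend $\vartheta$ homogeneously with degree $-2$.

The function $\vartheta$ is invariant under all isometries of $\Lambda$ that
preserve the cone. Indeed, $\Lambda^\vee/\Lambda$ has five nonzero isotropic
classes. The function equal to $1$ at $0$, to $-1$ on these classes and to $0$
elsewhere is fixed by the Weil representation, and its additive lift
\cite[Theorem 14.3]{Bo} is $\vartheta/12$. It is a quaternionic theta constant of
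the kind studied in \cite{FH}.

An isotropic line $\ell\subset\Lambda/p\Lambda$ determines a Kneser neighbour
$\Lambda_\ell$. It is generated by the vectors of $\Lambda$ orthogonal to $\ell$
and the vectors $u/p$, where $u\in\Lambda$ spans $\ell$ and
$p^2\mid\mathsf q(u)$. The lattices $\Lambda$ and $M$ are unique in their genera.
So we can transport $\vartheta$ to a function $\vartheta_\ell$ attached to
$\Lambda_\ell$.

Consider a point of $X_2\times X_2$ given by the triples
$(\CC/(\ZZ z_j+\ZZ),\langle\frac12\rangle,\phi_j)$. Let $\gamma$ be the matrix
modulo $p$, in the bases $(z_j,1)$, of the pairing
$\langle\phi_2\phi_1^{-1}u_1,u_2\rangle$, where $\langle\,,\rangle$ is the
alternating form with $\langle z_2,1\rangle=1$. It is defined up to scalars. Let
$g\in\HH$ with $p\nmid Ng$. If $\gamma$ can be scaled so that $(\gamma,g)$ spans an
isotropic line $\ell$, we let $\vartheta_g$ be the restriction of $\vartheta_\ell$
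to $\xi=0$. The remaining choice of sign does not matter. On the other components
we put $\vartheta_g=0$.

The group $\Gamma_0(2)^2$ acts on $R$ by $A\mapsto\gamma_1A\,{}^t\gamma_2$, and it
acts in the same way on $\gamma$. Hence $\vartheta_g$ is a modular form of weight
$(2,2)$ on $X_2\times X_2$, invariant under the diagonal action of $G$. For the
same reason it is invariant under the diagonal Atkin--Lehner involution at $2$. It
depends only on $g$ modulo $p$ up to scalars, and it does not change when $g$ is
multiplied by units on either side.

We call a form of weight $(2,2)$ \emph{admissible} if it is $3$-integral,
$G$-invariant, and a sum of products $f_1\otimes f_2$ in which $f_1,f_2$ belong to
the same cuspidal representation, new at $2$. Below, $\nu$ runs over generators of
the four right ideals of $\HH$ of norm $3$.

\begin{lemma}\label{admissible}
If $Ng/Ng'$ is a square modulo $p$, then $(\vartheta_g-\vartheta_{g'})/24$ is
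admissible. The forms $(T_3\otimes1)\vartheta_g$ and $\sum_\nu\vartheta_{g\nu}$
have the same coefficients at all $(m,m')$ with $3\nmid mm'$.
\end{lemma}
\begin{proof}
On every component we can choose coordinates in which $\gamma$ is antidiagonal.
Then $\ell\subset M/pM$, and $\vartheta_g$ is given by \eqref{fourier} with
$\xi=0$ and $M$ replaced by $M_\ell$. This proves integrality. The terms with
$mm'=0$ do not depend on $g$. With the symmetries above, this proves cuspidality.

For a prime $r\nmid2p$, we claim that $T_r\otimes1$ and $1\otimes T_r$ agree on
$\vartheta_g$. This symmetry is familiar for Maass lifts \cite{Hei}. Both
coefficients at $(m,m')$ are sums over $\eta$ with $N\eta=rmm'$. The first involves
the vectors $(rm,m',\eta)$ and $(m/r,m',\eta/r)$, and the second involves
$(m,rm',\eta)$ and $(m,m'/r,\eta/r)$. The four vectors differ by unit similitudes
of $M\otimes\ZZ_p$, which also match the four corresponding lines $\ell$. So they
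obey the same condition at $p$. What remains is the elementary identity
$$S(i+1,j,k)+rS(i-1,j,k-1)=S(i,j+1,k)+rS(i,j-1,k-1),$$
where $i,j,k$ are the $r$-adic valuations of $m,m',\eta$ and
$S(i,j,k)=\sum_{0\leq e\leq\min(i,j,k)}r^e$. By strong multiplicity one, only
products from the same representation occur.

Since $4\mid N\eta$ implies $\eta\in2\HH$, the operator $U_2\otimes U_2$ fixes
$\vartheta_g$. On forms old at $2$, the eigenvalues of $U_2$ have absolute value
$\sqrt2$. So only new forms occur.

For the last claim, let $N\eta=3mm'$ with $3\nmid mm'$. Exactly one $\nu$ has
$3\mid\eta\nu$, and $(3m,m',\eta)\mapsto(m,m',\eta\nu/3)$ matches the terms on the
two sides.
\end{proof}

The point $Q$ lies above $z_0=\delta/2$. Let $\partial$ be the Maass--Shimura
operator with holomorphic part $\theta=q\,d/dq$. Let
$\Delta_8=q\prod(1-q^n)^8(1-q^{2n})^8$, which spans $S_8(\Gamma_0(2))$ and has no
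zeros away from the cusps over $\ZZ[\frac12]$. For $c\in C$ define
$$\Phi(c,g)=\frac{(\partial_1\partial_2\vartheta_g)(Q,Qc)}{12\,\Delta_8(z_0)},
\qquad
\Psi(c,g)=\Phi(c\pi,g)+\Phi(c\bar\pi,g)-\sum_\nu\Phi(c,g\nu).$$
At ordinary CM points, $\partial$ agrees with the $3$-adic operator $\theta$ after
division by the periods \cite{Ka}. As $\theta_1\theta_2\vartheta_g/24$ has integral
expansions, $\Phi(c,g)$ is algebraic and $3$-integral.

We identify $\OO_K$ with the sublattice of $R$ spanned by $1=\mat01{-1}0$ and
$\delta=\mat1002$. Then $\gamma=c$ at the point $(Q,Qc)$.

\begin{lemma}\label{plane}
Let $u_1=(\alpha,\eta)$ and $u_2=(\delta\alpha',\eta')$ be orthogonal vectors of
$\OO_K\oplus\HH$, with $\mathsf q(u_1)=p^2$, $\mathsf q(u_2)=2p^2$ and
$\alpha\equiv\alpha'\equiv1\pmod2$. Suppose that modulo $p$ they span a line
$\ell=\langle(c,g)\rangle$ with $c\neq0$. Then $\Phi(c,g)=(N\alpha'-N\alpha)/p^2$.
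\end{lemma}
\begin{proof}
Put $f_1=\mat0110$ and $f_2=\mat{-1}002$. The point in question is
$Z_0=z_0f_1+f_2/2$. The lattice $R$ is spanned by $(f_1\pm1)/2$ and
$(f_2\pm\delta)/2$. Since $8\mid N\eta$ and $16\mid N\eta'$, we have $\eta\in2\HH$
and $\eta'\in4\HH$. So the vectors $(f_j\pm u_j/p)/2$ span a copy of $R$ in
$\Lambda_\ell$, and $(f_2\pm u_2/p)/4\in\Lambda_\ell^\vee$. This copy is therefore
an orthogonal summand. Its complement is even and positive definite, of rank $4$
and determinant $4$, hence isometric to $\HH$. We obtain an isometry
$\Lambda\to\Lambda_\ell$ that fixes $f_1,f_2$ and sends $1,\delta$ to
$u_1/p,u_2/p$.

Consider the Hessian at $u=0$ of
$$u\longmapsto\vartheta\bigl(Z_0+u-\mathsf q(u)\bar Z_0/(Z_0,\bar Z_0)\bigr),
\qquad u\in(\OO_K\oplus\HH)\otimes\CC,$$
as a self-adjoint operator. It commutes with the isometries of $\Lambda$ fixing
$f_1,f_2$, so it acts by scalars on $1$, on $\delta$ and on $\HH$. Its trace is
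zero. Indeed, the exponents in \eqref{fourier} are isotropic, so $\vartheta$ is
harmonic, and in six variables this property is conformally invariant in weight
$2$.

On $\OO_K\otimes\CC$ our chart is the disc model of the product of two half
planes. In suitable isotropic coordinates $w_1,w_2$, which the reflection in $1$
interchanges, the Taylor coefficients are the derivatives
$\partial_1^i\partial_2^j/i!j!$. On $\xi=0$ we have
$\vartheta=\Theta(z_1)\Theta(z_2)$, where $\Theta=1+24q+\cdots$ spans
$M_2(\Gamma_0(2))$. The Atkin--Lehner involution shows that
$\partial\Theta(z_0)=0$. The Rankin--Cohen identity
$2\Theta\,\partial^2\Theta-3(\partial\Theta)^2=48\Delta_8$ then shows that the
quadratic term is $12\Delta_8(z_0)(w_1^2+w_2^2)$.

Scale $\mathsf q$ so that it equals $-w_1w_2$ on this plane. It follows that the
whole quadratic term is $24\Delta_8(z_0)$ times the difference of the norms of the
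projections of $u$ to $1$ and to $\delta$. For $\vartheta_\ell$ we must project to
$u_1$ and $u_2$ instead. The restriction to $\OO_K\otimes\CC$ then has trace
$24\Delta_8(z_0)(N\alpha-N\alpha')/p^2$. The coefficient of $w_1w_2$ is $-\frac12$
times this trace.
\end{proof}

\begin{lemma}\label{values}
Let $m_1,m_2$ be positive integers, let $\alpha,\beta\in\OO_K$ be nonzero, and let
$Ng=m_1m_2$.
\begin{itemize}
\item[(a)] If $m_1N\alpha+m_2N\beta=p$, then
$\Phi(\alpha\beta,g)\equiv m_1m_2\Re(\alpha^2\beta^2)$.
\item[(b)] If $m_1N\alpha+3m_2N\beta=p$, then
$\Psi(\alpha\beta,g)\equiv m_1m_2\Re(\alpha^2\beta^2)$.
\end{itemize}
\end{lemma}
\begin{proof}
For (a), the map
$$\OO_K\to\OO_K\oplus\HH,\qquad
e\mapsto\bigl(m_1\alpha^2e-m_2\beta^2\bar e,\ \Tr(\alpha\bar\beta e)g\bigr)$$
multiplies norms by $p^2$. Modulo $p$ it equals
$\Tr(\alpha\bar\beta e)(m_1\alpha/\bar\beta,g)$. Lemma~\ref{plane}, applied to the
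images of $1$ and $\delta$, gives the value
$4m_1m_2\Re(\alpha^2\bar\beta^2)/p^2$. One of $\alpha,\beta$ is prime to $3$, and
its square is $1$ modulo $3$. This proves (a). Part (b) follows, because
$\pi^2+\bar\pi^2=-2$ and each $\Phi(\alpha\beta,g\nu)\equiv0$.
\end{proof}

We call a function of $g$ \emph{negligible} if its reduction depends only on the
quadratic character of $Ng$ modulo $p$. The next two lemmas are all that we will
use about the values of $\Phi$.

\begin{lemma}\label{nonzero}
For some $c\in C$, the function $\Psi(c\pi^2,g)-\Psi(c,g)$ is not negligible.
\end{lemma}
\begin{proof}
Suppose the contrary. If $p>54$, write $p=m_1+27m_2$ with $m_2=1$ or $2$, and take
$Ng=m_1m_2$. Lemma~\ref{values}(b) gives $\Psi(\pi^2,g)\equiv-pm_2$ and
$\Psi(1,g)=\Psi(1,3g)\equiv0$. The two choices of $m_2$ give a contradiction.

Seven primes remain. For $p=23,31,47$ we have $\delta=\pi^6,\pi^{16},\pi^{12}$ in
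$C$, respectively, and for $p=53$ we have $\delta\pi=\pi^{28}$. So
$\Psi(c,g)-\Psi(1,g)$ is negligible for the elements $c$ below. The table gives
the data for Lemma~\ref{values}(b), applied to suitable integer multiples of $g$.
In the second row we take $g=4+i$, which is proportional to $3-5i$ modulo $23$.
$$\begin{array}{c|c|c|c|c|c}
p&c&Ng&(m_1,m_2)\text{ for }1&(m_1,\alpha,m_2,\beta)\text{ for }c&
\Psi(c,g)-\Psi(1,g)\\ \hline
23&\delta&5&(20,1)&(4,\delta,5,1)&0\\
&&17&(17,2)&(17,1,1,\delta)&1\\ \hline
31&\delta&7&(28,1)&(7,1,4,\delta)&0\\
&&1&(4,9)&(25,1,1,\delta)&1\\ \hline
47&\delta&35&(35,4)&(5,1,7,\delta)&0\\
&&5&(20,9)&(16,\delta,5,1)&2\\ \hline
53&\delta\pi&5&(5,16)&(4,\delta,5,\pi)&2\\
&&34&(2,17)&(17,1,2,\delta\pi)&1
\end{array}$$
For each prime the two differences are distinct, a contradiction.

For $p=13,29,37$, let $\pi$ also denote translation of $c$ by $\pi$, and put
$(T\Phi)(c,g)=\sum_\nu\Phi(c,g\nu)$. By assumption
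$(\pi-\pi^{-1})(\pi+\pi^{-1}-T)\Phi$ is negligible. It remains so after applying
$\pi+\pi^{-1}+T$. The units of $\HH$ permute the four right ideals of norm $3$ as
the alternating group, so $T^2\Phi\equiv\Phi$ at all $g$ with $Ng\leq3$. Hence
$\Phi(c',g)-\Phi(c,g)$ is negligible on these $g$ whenever
$c'/c\in\langle\pi^6\rangle$.

For $p=13,37$ the order of $\pi$ is prime to $6$, and we take $c=1$, $c'=\pi$. For
$p=29$ we take $c=\delta$ and $c'=\delta\pi^6$, which equals both $3+2\delta$ and
$(3+\delta)\pi^2$ in $C$. Lemma~\ref{values}(a) gives the following values, again
a contradiction.
$$\begin{array}{c|c|c|c|c}
p&Ng&(m_1,\alpha,m_2,\beta)\text{ for }c&(m_1,\alpha,m_2,\beta)\text{ for }c'&
\Phi(c',g)-\Phi(c,g)\\ \hline
13&1&(4,1,9,1)&(1,1,4,\pi)&2\\
&3&(1,1,12,1)&(4,1,3,\pi)&0\\ \hline
37&1&(1,1,36,1)&(25,1,4,\pi)&2\\
&3&(25,1,12,1)&(1,1,12,\pi)&0\\ \hline
29&2&(25,1,2,\delta)&(1,3+\delta,2,\pi^2)&2\\
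&3&(27,1,1,\delta)&(1,3+2\delta,12,1)&0
\end{array}$$
This covers all the inert primes.
\end{proof}

\begin{lemma}\label{period}
If $\zeta\in C$ has order $3$, then $\Phi(\zeta,g)-\Phi(1,g)$ is not negligible.
\end{lemma}
\begin{proof}
Here $p\equiv5,23\pmod{24}$, and $\zeta$ is a square in $C$. We consider only $g$
for which $-Ng$ is a square modulo $p$. We show that the reduction of $\Phi(1,g)$
takes at most two values, while that of $\Phi(\zeta,g)$ takes at least three.

Every vector of $M$ with $\mathsf q=-1$ is a sum of two isotropic vectors. Indeed,
by Euclid's algorithm in $\HH$, an isometry takes it to $(m,m',\eta)$ with
$0<m\leq m'$ and $N\eta\leq m^2/2$, and this must be $(1,1,0)$. Apply this to
$f_1\in M_\ell\cong M$, where $\ell$ is the line for $c=1$ and $g$. One summand is
$(m,m',\eta)/p$ with $m+m'=p$ and $N\eta=mm'$. We have $mm'\neq0$, because
$(1,0,0)$ and $(0,1,0)$ are not in $M_\ell$. So $\eta$ is proportional to $g$
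modulo $p$, and Lemma~\ref{values}(a) gives $\Phi(1,g)\equiv m(p-m)\equiv0$ or $1$.

Call $\alpha=x+y\delta$ \emph{good} if $n=(p^2-N\alpha)/8$ is an odd integer. Then
$x$ is odd and $y$ is even. Let $\alpha$ and $\alpha'=x'+y'\delta$ be good, with
$y\equiv y'\pmod4$, and suppose that $\alpha$ and $\delta\alpha'$ represent
$\zeta$. Up to the signs of $y$ and $y'$, the last condition says that
$$3x^2\equiv2y^2,\qquad x'^2\equiv6y'^2\pmod p.$$
With the integer $k=(yx'-xy')/4$, consider
$$f(u,u')=p^2(u^2+2u'^2)-N(u\alpha+u'\delta\alpha')=8(nu^2-2kuu'+2n'u'^2).$$
Assume that $f$ is positive definite, which is so if $N\alpha+N\alpha'<p^2$. It is
anisotropic over $\QQ_2$, since $k^2-2nn'\equiv2,3\pmod4$. By the Hasse--Minkowski
theorem it embeds in $\HH\otimes\QQ$. If $\delta\alpha'\equiv r\alpha\pmod p$, then
$f$ is integral on the lattice spanned by $(1,0)$ and $(-r,1)/p$. All maximal
integral lattices in $\HH\otimes\QQ$ are isometric to $\HH$. So there are
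$\eta,\eta'\in\HH$ with $N(u\eta+u'\eta')=f(u,u')$ and $\eta'\equiv r\eta\pmod p$.
Lemma~\ref{plane} gives $\Phi(\zeta,\eta)\equiv N\alpha'-N\alpha$.

It remains to obtain every residue modulo $3$ in this way. Two choices of $\alpha$
with incongruent norms, and two such choices of $\alpha'$, are enough. For $p<376$,
suitable choices are listed in Table~\ref{tbl}. All pairs there satisfy
$N\alpha+N\alpha'<p^2$, except the pair of last entries for $p=29$ and for $p=47$.
For these two, $2nn'-k^2$ equals $2p^2$ and $6p^2$, so $f$ is still positive
definite.

\begin{table}[ht]
\begin{small}
$$\begin{array}{r|l|l}
p&(x,y)&(x',y')\\ \hline
23&(1,6),(15,2),(17,10)&(1,2)\\
29&(13,6),(11,14)&(13,2),(19,6)\\
47&(9,2),(31,14)&(1,14),(15,22)\\
53&(15,24),(9,28)&(15,8),(23,16)\\
71&(5,12),(27,8)&(5,4),(51,16)\\
101&(9,24),(15,40)&(9,8),(55,4)\\
149&(7,44),(25,72)&(25,24),(33,16)\\
167&(7,18),(41,10)&(7,6),(63,54)\\
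173&(3,10),(77,26)&(27,30),(45,50)\\
191&(15,54),(25,90)&(15,18),(25,30)\\
197&(3,30),(77,18)&(3,10),(77,6)\\
239&(23,14),(15,74)&(31,34),(7,54)\\
263&(11,24),(53,20)&(11,8),(93,28)\\
269&(9,16),(65,4)&(47,12),(7,44)\\
293&(39,60),(9,104)&(39,20),(47,36)\\
311&(17,30),(63,38)&(17,10),(87,22)\\
317&(5,14),(67,66)&(45,42),(75,70)\\
359&(5,24),(59,4)&(5,8),(147,52)
\end{array}$$
\end{small}
\caption{Good elements $\alpha$ and $\alpha'$, up to conjugation}\label{tbl}
\end{table}

Now let $p>376$. Let $L\subset\OO_K$ be the lattice of index $p$ in which $\alpha$,
or $\alpha'$, must lie. By the congruences above, its nonzero elements have norm at
least $p/3$. The sublattice $L'$ on which $4\mid y$ has covolume $\sqrt{32}\,p$. An
element of $L'$ is good when $x\equiv\pm e\pmod8$, for a certain odd $e$.

We claim that $L'$ has a basis $u,u'$ with $4\nmid x(u)$ and $Nu\leq22p/3$. A
shortest vector has norm at most $(2/\sqrt3)\sqrt{32}\,p<7p$. If its first
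coordinate is divisible by $4$, then it lies in $4L$ and has norm at least $16p/3$.
In that case the second vector of a reduced basis has odd first coordinate and norm
at most $6p+4p/3$. This proves the claim.

If $x(u)$ is odd, then $u$ or $5u$ is good, and $u'+ju$ is good for
$j\equiv j_0,j_0+2\pmod8$, for some $j_0$. If $x(u)\equiv2\pmod4$, then $u'+ju$ is
good for $j\equiv j_0,j_0+1\pmod4$, and we use $j_0,j_0+1,j_0+5$. In either case,
after shifting $j_0$, we find three good vectors, pairwise independent modulo $3$,
of norm at most
$$25Nu+32p^2/Nu<188p<p^2/2.$$
The norms on the four lines of $\OO_K/3$ are $0,0,1,2$. So two of our three vectors
have incongruent norms.
\end{proof}

\section{Rational points on the curve of level $2p$}

We return to the solution $(x,y,z)$.

\begin{lemma}\label{onetwo}
Cases \textup{(i)} and \textup{(ii)} do not occur.
\end{lemma}
\begin{proof}
If $p$ splits in $K$, then $p\neq13$, and by Lemma~\ref{congr} the image of $\rho$
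normalises a split Cartan subgroup. A $\QQ$-curve of degree $2$ over a quadratic
field with this property has potentially good reduction outside $6$
(\cite[Proposition 3.4]{El}; see also \cite{LF}, which covers real fields). This
contradicts $|y|>1$. So $p$ is inert, and we use the notation of
Section~\ref{s:theta}.

\emph{The global relation.} Let $P=(E,\langle(0,0)\rangle,\phi)\in X_2$, with
$\phi$ as in Lemma~\ref{congr}. Let $\iota$ be the Atkin--Lehner involution at $2$
composed with $\delta\in C$; it fixes $Q$. Let $n:G_\QQ\to G$ be the usual action
on $E_0[p]$. Then $\sigma Q=Qn(\sigma)$. Lemma~\ref{congr} says that $\sigma P$ is
$Pn(\sigma)$ for $\sigma\in G_F$ and $(\iota P)n(\sigma)$ otherwise. Hence
$D=P+\iota P$ satisfies $\sigma D=Dn(\sigma)$ for all $\sigma$.

Let $\Pi$ be a cuspidal representation on $X_2$ that is new at $2$, and hence has
no CM. Let $\psi$ be a character of the non-split torus $C$. It occurs at most once
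in the differentials belonging to $\Pi$. So the components $D_\psi$ and $Q_\psi$ in
the $\Pi$-part of the Jacobian lie in a single copy of the space $W$ of
Theorem~\ref{nek}, with $\chi=\psi\circ n$.

If $Q_\psi\neq0$, then $D_\psi=\lambda Q_\psi$ for a scalar $\lambda$. Let $\sigma$
be complex conjugation. Acting on points by $\sigma$ and then by $n(\sigma)^{-1}$ is
linear, fixes $D$ and $Q$, and interchanges $\psi$ with $\psi^{-1}$. So
$D_{\psi^{-1}}=\lambda Q_{\psi^{-1}}$ with the same $\lambda$. If $Q_\psi=0$, then
likewise $Q_{\psi^{-1}}=0$. In both cases
$$D_\psi\otimes Q_{\psi^{-1}}=Q_\psi\otimes D_{\psi^{-1}}.$$

Let $\log$ be the $3$-adic logarithm of the Jacobian, with values in the dual of
the space of differentials. An admissible form $\BB$ is an integral bilinear form
on this dual, and it pairs $(\Pi,\psi)$ only with $(\Pi,\psi^{-1})$. Therefore
\begin{equation}\label{global}
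\BB(r\log D,\,r'\log Q)=\BB(r\log Q,\,r'\log D)
\end{equation}
for all $r,r'$ in the commutative ring generated by $C$ and $T_3$.

\emph{The logarithm of $Q$.} The point $Q$ is a canonical lift. Let $u$ be the
Serre--Tate coordinate on its residue disc. Write a differential there as
$f(u)\,du/u$, and define the integral functional $w$ by $w(f)=(\theta f)(1)$, where
$\theta=u\,d/du$. The following is a special case of a computation of Bertolini,
Darmon and Prasanna \cite{BDP}.

If $Q_u$ denotes the point with coordinate $u$, then
$T_3Q=Q\pi+(Q_1+Q_\omega+Q_{\omega^2})\pi^{-1}$. With $\EE=\pi^2-T_3\pi+3$ we get
$$(\EE\log Q)(f)=-\sum_{j=1}^2\int_1^{\omega^j}f(u)\frac{du}u.$$
For $f=u^m$, the right side is $3/m$ if $3\nmid m$ and $0$ otherwise. In both cases
it is $3m$ modulo $9$. By continuity,
\begin{equation}\label{logQ}
\EE\log Q=3w_0,\qquad\text{where }w_0\equiv w.
\end{equation}

\emph{The logarithm of $D$.} Up to an unramified twist, $E$ is congruent to $E_0$
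modulo $b\sqrt3$, and $3\mid b$. So $P=Q_uh$ for some $h\in G$ and some $u$ with
$v_3(u-1)\geq\frac32$. We have $u\neq1$, because $j(E)$ is not integral. A Frobenius
element of $G_F$ acts on both $P$ and $Q$ as $\pi$. The reduction of $E_0$ has only
the automorphisms $\pm1$, so $h$ commutes with $\pi$. Thus $h\in C$.

The involution $\iota$ sends $u$ to $u^{\delta/\bar\delta}=u^{-1}$. With
$\tau=\log u\neq0$ we find
$$\log(Q_u+\iota Q_u-2Q)(f)
=2\sum_{k\geq1}(\theta^{2k-1}f)(1)\frac{\tau^{2k}}{(2k)!}=\tau^2w_1(f),$$
where $w_1\equiv w$. Put $\varepsilon=\tau^2/3$, which is nonzero and congruent to
$0$. Then
\begin{equation}\label{logD}
\EE\log D=3h(2w_0+\varepsilon\EE w_1).
\end{equation}

\emph{The contradiction.} Let $c\in C$ and take $r=\EE$, $r'=c\EE$ in
\eqref{global}. By \eqref{logQ} and \eqref{logD},
\begin{equation}\label{exact}
\BB\bigl(2w_0+\varepsilon\EE w_1,\ ch^{-1}w_0\bigr)
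=\BB\bigl(w_0,\ ch(2w_0+\varepsilon\EE w_1)\bigr).
\end{equation}
Reducing, we get for every admissible $\BB$ and every $c$ that
\begin{equation}\label{first}
\BB(w,ch^2w)\equiv\BB(w,cw).
\end{equation}
Take $\BB=(\vartheta_g-\vartheta_{g'})/24$ as in Lemma~\ref{admissible}. By the
comparison of $\theta$ with $\partial$, the number $\BB(w,cw)$ is a fixed unit
times $\Phi(c,g)-\Phi(c,g')$. So $\Phi(c,g)-\Phi(1,g)$ is negligible for all
$c\in\langle h^2\rangle$. By Lemma~\ref{period}, the order of $h$ is prime to $3$.

Now sum \eqref{exact} over a coset of $\langle h^2\rangle$. The terms without
$\varepsilon$ cancel exactly. Divide by $\varepsilon$, reduce, and use
\eqref{first} for $\BB$ and $(T_3\otimes1)\BB$. As the number of summands is prime
to $3$, we obtain $\BB(\EE w,cw)\equiv\BB(w,c\EE w)$ for all $c$. That is,
$$\BB\bigl(w,\ c(\pi-\pi^{-1})(\pi+\pi^{-1}-T_3)w\bigr)\equiv0.$$
Modulo $3$, the operator $\theta_1\theta_2$ kills the coefficients with
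$3\mid mm'$. So the last part of Lemma~\ref{admissible} shows that
$\Psi(c\pi,g)-\Psi(c\pi^{-1},g)$ is negligible for all $c$. This contradicts
Lemma~\ref{nonzero}.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{s:end}

Let $(x,y,z)$ be a primitive solution with $|y|>1$, and let $p$ be a prime divisor
of $n$. Then $(x,y^{n/p},z)$ is a primitive solution with exponent $3p$.
Lemmas~\ref{easy}, \ref{three} and \ref{onetwo} exclude $p\geq11$.

The affine rational points on $Y^2=X^3+1$ have $X\in\{-1,0,2\}$, which excludes
$p=2$. The case $p=5$ is excluded by \cite{SS}. By \cite{PSS}, a primitive solution
to $x^3+w^7=z^2$ has $|w|\in\{0,1,2,17,65,113\}$. No cube greater than $1$ occurs,
so $p\neq7$. Hence $p=3$. Bruin's theorem \cite{Br} now gives
$(x,y^{n/3},z)=(-7,2,\pm13)$, and so $n=3$.

The solutions with $y=0$ are $(1,0,\pm1)$. Those with $|y|=1$ come from the integral
points on $Y^2=X^3\pm1$, and these give the rest of the list. \qed

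\end{document}
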